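\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\motion}{motion}

\title{An eigenvalue gap for distance-regular graphs\\ and the sharp form of Babai's motion conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-1.5cm}
\begin{abstract}
Babai conjectured that every non-identity automorphism of a primitive distance-regular graph of diameter at least $3$, other than a Johnson or a Hamming graph, moves at least $\alpha n$ of the $n$ vertices, where $\alpha>0$ is an absolute constant. Kivva proved this for bounded diameter, and Pyber and Skresanov obtained the bound $\Omega(n/(\log n)^6)$. We prove the conjecture. Moreover, with finitely many exceptions one can take $\alpha=1/2$, which is best possible. One ingredient is a gap theorem for distance-regular graphs whose second largest eigenvalue is close to $b_1-1$.
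\end{abstract}

\section{Introduction}

In this paper we show that a non-identity automorphism of a large distance-regular graph of diameter at least $3$ moves at least half of the vertices, unless the graph is a Johnson, a Hamming or a Taylor graph. This leads to a proof of the diameter-free form of Babai's conjecture on the minimal degree of the automorphism group, and gives the best constant for large graphs. The proof uses a spectral characterization of several classical families, which we describe first. The notation is standard and is recalled in Section~\ref{sec:prelim}.

\subsection{Graphs with second largest eigenvalue near $b_1-1$}

The representation theory of distance-regular graphs, developed by Terwilliger and Neumaier, yields the following classification.

\begin{theorem}[{\cite[Theorem 4.4.11]{BCN}}]\label{thm:classical}
A distance-regular graph with $d\geq 3$, $\mu\geq 2$ and $\theta_1=b_1-1$ is a Hamming graph, a Doob graph, a Johnson graph, a half cube, a locally Petersen graph or the Gosset graph.
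\end{theorem}

Kivva \cite[Theorems 1.2 and 1.4]{Kivva} replaced the equality by an inequality $\theta_1\geq(1-\varepsilon)b_1$ for geometric graphs. His characterization of Johnson graphs assumes $k\geq|\theta_d|^3$. His characterization of Hamming graphs needs $\varepsilon<1/(6\theta_d^4d)$ and a condition on the intersection numbers that forces one distance to dominate. (See \cite{LK} for recent progress on geometric graphs.) We prove a statement with an absolute $\varepsilon$ and with no structural assumption.

\begin{theorem}\label{thm:gap}
There is an absolute constant $k_0$ with the following property. Let $X$ be a distance-regular graph with $d\geq 3$, $k\geq k_0$, $\mu\geq 2$ and $\theta_1+1\geq\frac{199}{200}\,b_1$. Then either $X$ is a Hamming graph, a Doob graph, a Johnson graph or a half cube, or
\[\theta_1\leq b_2-2\qquad\text{and}\qquad k-\theta_1\geq 2\max(\lambda,\mu).\]
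\end{theorem}

\begin{remark}
The folded cubes of large degree satisfy the assumptions and have $\theta_1=k-4=b_2-2$ and $k-\theta_1=2\mu$. So neither inequality can be improved.
\end{remark}

\subsection{Motion of distance-regular graphs}

The \emph{motion} of a graph $X$ is the minimal degree of $\Aut(X)$, that is, the least number of vertices moved by a non-identity automorphism. (It is infinite if there is no such automorphism.) Babai \cite{Babai1,Babai2} proved that a strongly regular graph on $n\geq 29$ vertices has motion at least $n/8$, unless the graph or its complement is a Johnson graph, a Hamming graph or a union of cliques. He proposed the following extension.

\begin{conjecture}[Babai, see {\cite[Conjecture 6.6]{Kivva}}]\label{conj:babai}
For some absolute constant $\alpha>0$, every primitive distance-regular graph of diameter $d\geq 3$ on $n$ vertices, other than a Johnson or a Hamming graph, has motion at least $\alpha n$.
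\end{conjecture}

Kivva \cite{KivvaGap,Kivva} proved this with $\alpha$ depending on $d$. He also covered the imprimitive graphs, where the \emph{crown graphs} (complete bipartite graphs with a perfect matching removed) are the only further exceptions. The strongest previous result known to us is the following.

\begin{theorem}[Pyber, Skresanov \cite{PS}]
For some absolute constant $C>0$, every distance-regular graph of diameter $d\geq 3$ on $n$ vertices, other than a Johnson, a Hamming or a crown graph, has motion at least $Cn/d^6$.
\end{theorem}

Since $d=O(\log n)$ for $k\geq 3$, this gives motion $\Omega(n/(\log n)^6)$. We remove the dependence on the diameter and find the optimal constant. Recall that a \emph{Taylor graph} is a distance-regular graph with intersection array $\{k,\mu,1;1,\mu,k\}$. Taylor graphs are imprimitive, and the bipartite ones are the crown graphs.

\begin{theorem}\label{thm:main}
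There is an absolute constant $n_0$ such that every distance-regular graph $X$ of diameter $d\geq 3$ on $n\geq n_0$ vertices satisfies
\[\motion(X)\geq \frac n2,\]
unless $X$ is a Johnson graph, a Hamming graph or a Taylor graph. A Taylor graph that is not a crown graph has motion at least $n/2-O(n^{3/4})$.
\end{theorem}

Only finitely many graphs have fewer than $n_0$ vertices, so we obtain the following.

\begin{corollary}\label{cor:babai}
For some absolute constant $\alpha>0$, every distance-regular graph of diameter $d\geq 3$ on $n$ vertices, other than a Johnson, a Hamming or a crown graph, has motion at least $\alpha n$. In particular, Conjecture~\ref{conj:babai} is true.
\end{corollary}

\begin{remark}
The constant $1/2$ is optimal, also for primitive graphs. For odd $N\geq 7$ the half $N$-cube is primitive, and a transposition of two coordinates moves exactly half of its vertices. Infinitely many non-bipartite Taylor graphs have motion less than $n/2$ (Remark~\ref{rem:taylor}), so these graphs have to be listed separately. We do not compute $n_0$ or $\alpha$.
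\end{remark}

\subsection{Outline of the proofs}

Suppose that an automorphism moves fewer than $n/2$ vertices. A version of Babai's spectral bound \cite{Babai1} then gives $k-\theta_1<2\max(\lambda,\mu)$. The earlier proofs go on to find a clique geometry by Metsch's theorem. This needs $\lambda^2$ to be large compared with $k\mu$, which fails even for Hamming graphs of large diameter over a fixed alphabet. We use Metsch's theorem only when $\lambda$ is a constant fraction of $k$. Our main tool is the Euclidean representation given by the $\theta_1$-eigenspace.

When $\theta_1$ is close to $b_1-1$, every induced quadrangle is represented by an approximate parallelogram. This determines $b_2$ exactly. If the graph also contains a $3$-dimensional cube, then the alternating sum of its eight vectors has negative squared length unless $\theta_1=b_1-1$ or $\theta_1\leq b_2-2$. To find a cube we use, as in \cite{Kivva}, the fact that the neighborhood graphs have smallest eigenvalue at least $-2$. This proves Theorem~\ref{thm:gap}.

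For $\mu=1$ there are no quadrangles, and we follow the displacement $\dist(x,gx)$ of an automorphism $g$. Unless the graph contains two nearby ``parallel'' edges, the number of vertices of given displacement grows quickly. Such growth contradicts the edge expansion of the set of moved vertices, a tool brought to this problem by Pyber and Skresanov \cite{PS}. Parallel edges, in turn, force the local structure of a doubled Odd graph, and an analog of the cube inequality finishes the proof. We do not use the earlier motion bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Distance-regular graphs}

Our general reference is \cite{BCN}. Throughout, $X$ is a distance-regular graph with $n$ vertices, degree $k$, diameter $d\geq 3$ and intersection numbers $a_i,b_i,c_i$. We put $\lambda=a_1$ and $\mu=c_2$, and $k_i$ is the number of vertices at distance $i$ from a given vertex. Recall that $b_i$ is non-increasing, $c_i$ is non-decreasing, $k_ib_i=k_{i+1}c_{i+1}$, and $c_i\leq b_j$ for $i+j\leq d$. The distinct eigenvalues are $k=\theta_0>\theta_1>\dots>\theta_d$, and
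\[\gamma=k-\theta_1\]
is the \emph{spectral gap}. We write $N(x)$ for the set of neighbors of $x$ and $X(x)$ for the graph induced on it. A \emph{quadrangle} is an induced $4$-cycle.

The \emph{half $N$-cube} is the graph on the binary words of length $N$ and even weight, adjacent when they differ in two positions. A \emph{Doob graph} has the same intersection array as the Hamming graph $H(d,4)$. The \emph{doubled Odd graph} of degree $k$ is the inclusion graph on the subsets of $\{1,\dots,2k-1\}$ of sizes $k-1$ and $k$; the distance between $A$ and $A'$ is $|A\triangle A'|$.

We need the following results.

\begin{theorem}[Hiraki, Koolen \cite{HK}]\label{thm:HK}
Let $k\geq 3$ and $h=\max\{i:(c_i,b_i)=(c_1,b_1)\}$. Then $d<k^3h/2$.
\end{theorem}

\begin{theorem}[Godsil \cite{Godsil}, see {\cite[Section 5.3]{BCN}}]\label{thm:godsil}
If $k\geq 3$ and $\theta\neq\pm k$ is an eigenvalue of multiplicity $f$, then $k\leq (f-1)(f+2)/2$.
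\end{theorem}

\begin{theorem}[Koolen, Park \cite{KP}]\label{thm:KP}
Fix $\varepsilon>0$. With finitely many exceptions, a distance-regular graph with $k\geq 3$, $d\geq 3$ and $\mu\geq\varepsilon k$ either has $d=3$ and is bipartite or antipodal, or has $d=4$ and is both bipartite and antipodal.
\end{theorem}

\begin{theorem}\label{thm:local}\leavevmode
\begin{enumerate}
\item \textup{(Terwilliger, see \cite[Theorem 4.4.3]{BCN}.)} The smallest eigenvalue of $X(x)$ is at least $-1-b_1/(\theta_1+1)$.
\item \textup{(Bussemaker, Neumaier \cite{BN}.)} No graph has its smallest eigenvalue in the open interval $(-2.0065,-2)$.
\item \textup{(Cameron, Goethals, Seidel, Shult \cite{CGSS}, see \cite[Theorem 3.12.2]{BCN}.)} A connected regular graph with more than $28$ vertices and smallest eigenvalue at least $-2$ is a complete multipartite graph $K_{2,\dots,2}$, or the line graph of a connected graph that is regular or bipartite semiregular.
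\end{enumerate}
\end{theorem}

\subsection{Geometric distance-regular graphs}

By Delsarte's bound, a clique of $X$ has at most $1+k/|\theta_d|$ vertices. The graph is \emph{geometric} if its edges can be partitioned into cliques of this size, called \emph{lines}.

\begin{theorem}\label{thm:geom}\leavevmode
\begin{enumerate}
\item \textup{(Metsch, see \cite[Proposition 2.6]{PS}.)} If $\lambda^2\geq 4k\mu$, then $X$ has a clique of size at least $\lambda/2$.
\item \textup{(Koolen, Bang \cite{KB}.)} For fixed $M$, all but finitely many distance-regular graphs with $d\geq 3$, $\mu\geq 2$ and $\theta_d\geq -M$ are geometric. A geometric graph with $\mu\geq 2$ has $d<\theta_d^2$.
\item \textup{(See \cite{BHK,KB}.)} Let $X$ be geometric, $m=-\theta_d$ and $s=k/m$. Every vertex lies on exactly $m$ lines and is within distance $d-1$ of every line. If a vertex is at distance $i$ from a line, then the number $\psi_i$ of points of the line nearest to it depends only on $i$. There are integers $\tau_i$, with $\tau_0=0$ and $\tau_1=1$, such that
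\[b_i=(m-\tau_i)(s+1-\psi_i),\qquad c_{i+1}=\tau_{i+1}\psi_i\qquad(0\leq i\leq d-1).\]
In particular, $\psi_i\leq\min(s,c_{i+1})$ and $\tau_i<m$ for $i\leq d-1$.
\end{enumerate}
\end{theorem}

\subsection{The Euclidean representation}

Let $(u_i)$ be the standard sequence of $\theta_1$, defined by $u_0=1$ and
\begin{equation}\label{eq:u}
c_iu_{i-1}+a_iu_i+b_iu_{i+1}=\theta_1u_i .
\end{equation}
This sequence is strictly decreasing, the matrix $(u_{\dist(x,y)})$ is positive semidefinite, and the multiplicity of $\theta_1$ is $n/\sum_i k_iu_i^2$ (Biggs' formula); see \cite[Section 4.1]{BCN}. Choose vectors $\hat x$, indexed by the vertices, with $\langle\hat x,\hat y\rangle=\frac{k}{2\gamma}u_{\dist(x,y)}$. Put
\[\sigma_i=\frac{k(1-u_i)}{\gamma},\qquad \omega_i=\sigma_{i+1}-\sigma_i,\qquad \sigma(x,y)=\sigma_{\dist(x,y)}=\|\hat x-\hat y\|^2 .\]
Then $0=\sigma_0<\sigma_1=1<\sigma_2<\cdots$, so the map $x\mapsto\hat x$ is injective. The triangle inequality gives $\sigma_i\leq i^2$. Equation~\eqref{eq:u} becomes
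\begin{equation}\label{eq:omega}
b_i\omega_i=c_i\omega_{i-1}+k-\gamma\sigma_i\quad(1\leq i\leq d-1),\qquad\text{so}\qquad \omega_1=\frac{\theta_1+1}{b_1}.
\end{equation}
If $\sum\alpha_x=\sum\beta_y=0$, then
\begin{equation}\label{eq:inner}
2\Big\langle\sum\alpha_x\hat x,\sum\beta_y\hat y\Big\rangle=-\sum_{x,y}\alpha_x\beta_y\,\sigma(x,y).
\end{equation}
An ordered pair $xx'$ of adjacent vertices is an \emph{edge at $x$}. Its \emph{vector} is the unit vector $\hat x'-\hat x$.

\begin{definition}
Let $r\geq 1$. Edges $xx'$ and $yy'$ are \emph{parallel at distance $r$} if
\[\dist(x,y)=\dist(x',y')=r,\qquad \dist(x,y')=\dist(x',y)=r+1.\]
\end{definition}

\begin{lemma}\label{lem:parallel}
If two edges are parallel at distance $r$, then their vectors $e,e'$ satisfy $\|e-e'\|^2=2(1-\omega_r)$. Moreover, $c_{r+1}>c_r$ and $\gamma\geq(\lambda+2)/r^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:inner}, $\langle e,e'\rangle=\omega_r$, which gives the first claim. The neighbors of $x$ at distance $r$ from $y'$ include $x'$ and the $c_r$ neighbors at distance $r-1$ from $y$. So $c_{r+1}>c_r$. Since $\omega_r\leq 1$, there is a least $j\geq 1$ with $\omega_j\leq 1$, and $j\leq r$. Then $\omega_{j-1}\geq 1$, and \eqref{eq:omega} gives $\gamma r^2\geq\gamma\sigma_j\geq k-b_j+c_j\geq\lambda+2$.
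\end{proof}

\subsection{The support of an automorphism}

For a non-identity automorphism $g$, we denote by $S$ the set of vertices moved by $g$ and put $\delta=|S|/n$. Let $\partial S$ be the set of (unordered) edges with exactly one end in $S$.

\begin{lemma}\label{lem:support}\leavevmode
\begin{enumerate}
\item $(1-\delta)\gamma\leq|\partial S|/|S|\leq\max(\lambda,\mu)$.
\item If $\delta\leq 1/2$, then $|\partial S|/|S|\geq k/(2d)$.
\item If $\dist(z,x)\neq\dist(z,gx)$ for some $x$, then $z\in S$. If $\delta<1$, then some $x\in S$ has a common neighbor with $gx$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in (1) is the Rayleigh bound for the Laplacian, applied to $\mathbf 1_S-\delta$. A fixed neighbor of $x\in S$ is a common neighbor of $x$ and $gx$. This gives the second inequality and, since $X$ is connected, the last claim of (3). The first claim of (3) is clear. Part (2) is \cite[Proposition 2.8]{PS}, which extends a bound of Babai and Szegedy \cite{BS}.
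\end{proof}

\begin{lemma}\label{lem:families}
Half cubes, Doob graphs and doubled Odd graphs of diameter at least $3$ have motion at least $n/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:support}(3), it suffices to show that at most half of the vertices are equidistant from two distinct vertices $x,y$ with a common neighbor. In a half cube this proportion is $1/2$ or $3/8$, according as $\dist(x,y)$ is $1$ or $2$. The same values occur in $H(d,4)$, and hence in a Doob graph, because the proportion is determined by the intersection array. In a doubled Odd graph $x\triangle y$ consists of two elements, and the sets containing exactly one of them are not equidistant from $x$ and $y$. Their proportion is $k/(2k-1)>1/2$.
\end{proof}

\section{A gap below $b_1-1$}\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. We assume that $X$ satisfies its assumptions and that $k$ is sufficiently large. Put
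\[t=1-\omega_1\leq\frac1{200},\qquad\text{so that}\qquad\sigma_2=2-t.\]
By parts (1) and (2) of Theorem~\ref{thm:local}, every $X(x)$ has smallest eigenvalue at least $-2$. It is regular of degree $\lambda$, so part (3) applies to its components.

\begin{lemma}\label{lem:quad}
Let $x_1x_2x_3x_4$ be a quadrangle and $Q=\hat x_1-\hat x_2+\hat x_3-\hat x_4$.
\begin{enumerate}
\item $\|Q\|^2=2t$. In particular, $t\geq 0$ and $\|Q\|\leq 1/10$.
\item Every common neighbor of $x_2$ and $x_4$, other than $x_1$ and $x_3$, is adjacent to $x_1$.
\item If $z$ is adjacent to some $x_i$, then
\[\dist(z,x_1)+\dist(z,x_3)=\dist(z,x_2)+\dist(z,x_4).\]
\item $b_2=k-2\lambda+\mu-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:inner}, $\|Q\|^2=4\sigma_1-2\sigma_2=2t$. If $x_1x_2px_4$ is also a quadrangle, then $\|\hat p-\hat x_3\|\leq 1/5$ by (1), so $p=x_3$. This proves (2).

In (3) we may assume that $z$ is adjacent to $x_1$. If $\dist(z,x_3)=3$, then $\dist(z,x_2)=\dist(z,x_4)=2$ and we are done. Otherwise all four distances are at most $2$. Put
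\[\Theta=\sigma(z,x_2)+\sigma(z,x_4)-\sigma(z,x_1)-\sigma(z,x_3).\]
By \eqref{eq:inner}, $\Theta-t=2\langle Q,\hat z-\hat x_1\rangle$, so $|\Theta|\leq 1/5+t$. Replacing $\sigma$ by $\dist$ changes $\Theta$ by at most $2t$ and produces an integer. This integer must be $0$.

Summing (3) over $z\in N(x_1)$ gives $k+(2k+b_2-\mu)=2(k+b_1-1)$. As $b_1=k-\lambda-1$, this is (4).
\end{proof}

By a \emph{cube} we mean a family of vertices indexed by $\{0,1\}^3$ in which words at Hamming distance $i\in\{1,2\}$ index vertices at distance $i$.

\begin{lemma}\label{lem:cube}
If $X$ contains a cube, then $\theta_1=b_1-1$ or $\theta_1\leq b_2-2$.
\end{lemma}

\begin{proof}
Add the eight vectors of the cube, with signs given by the parity of the words. Opposite corners are at distance at most $3$, so \eqref{eq:inner} gives $12\sigma_1-12\sigma_2+4\sigma_3\geq 0$. Equivalently,
\begin{equation}\label{eq:cube}
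\omega_1-\omega_2\leq 1-\omega_1=t.
\end{equation}
By \eqref{eq:omega} we have $k-\gamma=b_1\omega_1-1$, and so $\gamma=\lambda+2+tb_1$. A face of the cube is a quadrangle. Hence Lemma~\ref{lem:quad}(4) gives $b_1+\mu-\gamma=b_2+1-tb_1$. Using \eqref{eq:omega} again,
\[b_2\omega_2=\mu\omega_1+k-\gamma(1+\omega_1)=(b_1+\mu-\gamma)\omega_1-1=(b_2+1-tb_1)\omega_1-1.\]
Therefore $b_2(\omega_1-\omega_2)=t+tb_1\omega_1=t(\theta_1+2)$. Now \eqref{eq:cube} reads $t(\theta_1+2)\leq tb_2$. Since $t\geq 0$, either $t=0$ or $\theta_1+2\leq b_2$.
\end{proof}

It remains to find a cube. Call an induced path $y,x,z$ \emph{good} if it lies in a quadrangle, and \emph{bad} otherwise. By Lemma~\ref{lem:quad}(2),
\begin{equation}\label{eq:good}
|N(x)\cap N(y)\cap N(z)|=\begin{cases}\mu-2&\text{if $y,x,z$ is good,}\\ \mu-1&\text{if $y,x,z$ is bad.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:mu3}
If $\mu\geq 3$, then $\mu\leq 6\leq\lambda$ and $X$ contains a cube.
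\end{lemma}

\begin{proof}
By \eqref{eq:good}, every $X(x)$ is connected of diameter $2$. So $k\leq\lambda^2+1$, and $\lambda\geq 6$. Since $b_1\geq\mu>1$, the graph $X(x)$ is not $K_{2,\dots,2}$. Thus it is the line graph of a connected regular or bipartite semiregular graph $Y_x$ with $k$ edges. Any two disjoint edges of $Y_x$ are joined by at least $\mu-2\geq 1$ and at most $4$ edges, so $\mu\leq 6$.

If $Y_x$ is bipartite semiregular, then two vertices in the same part have the same neighbors; otherwise we would find two disjoint edges that are not joined. So $Y_x=K_{r_1,r_2}$ with $r_1,r_2\geq 2$. If $Y_x$ is regular of degree $r$ on $v$ vertices, then every edge contains a neighbor of an end of a fixed edge. So $vr/2=k\leq 2r^2$, which gives $k\geq v^2/8$. In both cases $Y_x$ has $\Omega(k^2)$ cycles of length $4$; in the second case this is the standard count of $4$-cycles in a dense graph.

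A $4$-cycle of $Y_x$ is a quadrangle in $X(x)$, and two disjoint edges lie in at most two $4$-cycles. So every $X(x)$ contains $\Omega(k^2)$ pairs of vertices that are opposite in a quadrangle. A pair arises from at most $\mu\leq 6$ vertices $x$. Hence $X$ has $\Omega(nk^2)$ good paths. Choose adjacent $y,x$ for which the set $Z$ of vertices $z$ with $y,x,z$ good has size $\Omega(k)$.

We claim that $Z$, as a set of edges of $Y_x$, contains a $4$-cycle. If $Y_x$ is regular, this holds because $|Z|=\Omega(v^2)$. If $Y_x=K_{r_1,r_2}$, then any two disjoint edges are joined by exactly two edges. As $Z\neq\emptyset$, \eqref{eq:good} shows that $\mu=4$ and that $Z$ consists of all edges disjoint from $y$. By Lemma~\ref{lem:quad}(4), $0<b_2=(r_1-2)(r_2-2)$. So $r_1,r_2\geq 3$, and the claim follows.

Thus $Z$ contains a quadrangle $z_1z_2z_3z_4$. Complete each path $y,x,z_i$ to a quadrangle $yxz_iz_i'$. Lemma~\ref{lem:quad}(3) for $yxz_jz_j'$ and the vertex $z_i$ gives $\dist(z_i,z_j')=\dist(z_i,z_j)+1$. The same lemma for $yxz_iz_i'$ and the vertex $z_j'$ gives
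\[\dist(z_i',z_j')=\dist(z_i,z_j')-1=\dist(z_i,z_j).\]
So the vertices $z_i$ and $z_i'$ form a cube.
\end{proof}

\begin{lemma}\label{lem:mu2}
If $\mu=2$, then $X$ contains a cube.
\end{lemma}

\begin{proof}
By \eqref{eq:good}, a path $y,x,z$ is bad exactly when $y$ and $z$ are at distance $2$ in $X(x)$, and then they have only one common neighbor in $X(x)$. Let $B$ be the largest number of bad paths that begin with a given edge. We first show that
\begin{equation}\label{eq:B}
\text{either}\quad B=0,\qquad\text{or}\quad\lambda=O(k^{1/2})\ \text{ and }\ B=O(k^{2/3}).
\end{equation}
Bad paths come from non-complete components of the graphs $X(x)$. A component with at most $28$ vertices has $\lambda\leq 27$ and contributes at most $28$ to $B$. A larger non-complete component is the line graph of a regular or bipartite semiregular graph $Y$ without $4$-cycles, with degrees $2\leq r_1\leq r_2$. A vertex of degree $r_2$ in $Y$ is joined by paths of length $2$ to $r_2(r_1-1)$ distinct vertices, all of degree $r_2$. So $k\geq r_2^2(r_1-1)/2$, and $\lambda\leq 2r_2\leq\sqrt{8k}$. In the line graph, the number of vertices at distance $2$ from a given one is at most
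\[2(r_1-1)(r_2-1)\leq\min(2r_2^2,\,4k/r_2)\leq 4k^{2/3}.\]
This proves \eqref{eq:B}.

By \eqref{eq:B}, $b_1>B$, so $X$ contains a quadrangle $xypz$. By Lemma~\ref{lem:quad}(4), $b_2=k-2\lambda-2$. Since $b_2>0$, \eqref{eq:B} also gives $b_2>3B$.

Consider the $b_2$ neighbors $x'$ of $x$ with $\dist(x',p)=3$. They are at distance $2$ from $y$ and from $z$. For all but at most $2B$ of them there are quadrangles $xyy'x'$ and $xzz'x'$. Lemma~\ref{lem:quad}(3) for $xyy'x'$ gives $\dist(p,y')=2$ and $\dist(z,y')=3$. As $\mu=2$, the vertex $y'$ determines $x'$. So the path $y',y,p$ is bad for at most $B$ further choices of $x'$, and for some $x'$ there is also a quadrangle $ypp'y'$.

Since $\dist(x',p)=\dist(z,y')=3$, each of the pairs $\{x',p'\}$, $\{p,z'\}$, $\{y',z'\}$, $\{z,p'\}$ is at distance at least $2$. In particular, $p'\neq z'$. By Lemma~\ref{lem:quad}(1), consecutive edges in the list $pp'$, $yy'$, $xx'$, $zz'$ have vectors within $1/10$ of each other. Hence $\|\hat p'-\hat z'\|\leq 13/10<\sqrt{\sigma_2}$, so $p'$ is adjacent to $z'$. Thus $x,y,p,z,x',y',p',z'$ form a cube.
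\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Lemmas~\ref{lem:cube}--\ref{lem:mu2}, either $\theta_1=b_1-1$ or $\theta_1\leq b_2-2$. In the first case Theorem~\ref{thm:classical} applies, and $k>27$ excludes the locally Petersen graphs and the Gosset graph. In the second case Lemma~\ref{lem:quad}(4) gives $k-\theta_1\geq 2\lambda+6-\mu$. This is at least $2\max(\lambda,\mu)$, both for $\mu=2$ and for $\mu\leq 6\leq\lambda$.
\end{proof}

\section{Proof of Babai's conjecture}

We argue by contradiction, using infinite sequences of graphs and passing to subsequences freely. Asymptotic notation refers to such a sequence. We begin with the case $\mu=1$, which takes two subsections.

\begin{theorem}\label{thm:mu1}
Only finitely many distance-regular graphs with $d\geq 3$ and $\mu=1$ have motion less than $n/2$.
\end{theorem}

\subsection{Graphs with $\mu=1$: finding parallel edges}

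Suppose that there is a sequence of such graphs with $n\to\infty$, each with a non-identity automorphism $g$ for which $\delta<1/2$. Polygons have motion at least $n-2$, so $k\geq 3$.

Since $\mu=1$, every edge lies in a unique maximal clique, which we call a \emph{line}. Put $s=\lambda+1$ and $m=k/s$. Each line has $s+1$ points, each point is on $m\geq 2$ lines, and $b_1=(m-1)s\geq k/2$. Let $2\ell$ be the girth of the point-line incidence graph. Every triangle of $X$ lies in a line and there are no quadrangles, so $\ell\geq 5$. Distances between points in the incidence graph are twice those in $X$, and a shortest cycle of the incidence graph is isometric.

\begin{lemma}\label{lem:tree}
We have $|\partial S|\leq 3\,b_1^{1-j}|S|$, where $j=\lfloor(\ell-1)/4\rfloor\geq 1$.
\end{lemma}

\begin{proof}
The automorphism $g$ acts on the incidence graph. A non-backtracking walk of length less than $\ell$ with fixed ends is fixed pointwise, since otherwise the walk and its image would contain a cycle shorter than $2\ell$.

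Call an ordered incident pair $(p,q)$ an \emph{exit} if $p$ is fixed and $q$ is moved. Let $E_1$ and $E_2$ be the numbers of exits in which $p$ is a line and a point, respectively. An edge of $\partial S$ on a fixed line gives an exit of the first kind, and one on a moved line gives an exit of the second kind. An exit arises from at most $s$ edges, so $|\partial S|\leq s(E_1+E_2)$.

Consider the non-backtracking walks of length $2j$ that start with an exit. By the first paragraph, their end vertices are moved. These end vertices are also distinct. Indeed, two such walks with a common end would, after removal of their common final segment, form a non-backtracking walk of length at most $4j<\ell$ with fixed ends and a moved vertex.

A moved line has at least $s$ moved points, so there are at most $m|S|/s$ moved lines. Counting the end vertices, we get
\[E_1(m-1)b_1^{j-1}\leq m|S|/s,\qquad E_2\,s\,b_1^{j-1}\leq|S|.\]
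The lemma follows, as $m/(m-1)\leq 2$.
\end{proof}

\begin{lemma}\label{lem:girth}
We have $\gamma\leq 6$, $\ell=O(1)$, $k\to\infty$ and $|\partial S|/|S|=\Omega(k^{-2})$.
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:support}(1) and~\ref{lem:tree} give $\gamma\leq 6$. Consider a shortest cycle of the incidence graph and a point $x$ on it. If $\ell=2i$, the opposite point shows that $c_i\geq 2$. If $\ell=2i+1$, let $z_1,z_2$ be the two points of the cycle at distance $i$ from $x$. Then $z_2$ and all points of the line preceding $z_1$ on the way from $x$ are within distance $i$ of $x$. Hence $b_i\leq k-s-1<b_1$. In both cases $h<\ell/2$ in Theorem~\ref{thm:HK}, so $d\leq k^3\ell/4$. By Lemmas~\ref{lem:support}(2) and~\ref{lem:tree},
\[\frac{2}{k^2\ell}\leq\frac{|\partial S|}{|S|}\leq 3\,b_1^{1-j}.\]
Since $k\leq 2b_1$, we obtain $b_1^{j-3}\leq 6\ell$. As $b_1\geq 2$ and $\ell\leq 4j+4$, this bounds $\ell$. Now $d=O(k^3)$, so $n\to\infty$ implies $k\to\infty$.
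\end{proof}

The next lemma says that, when $m$ is large, squared Euclidean distance agrees with graph distance on any bounded scale.

\begin{lemma}\label{lem:flat}
Suppose that $m\to\infty$. For every fixed $j\geq 1$, eventually $d>j$, and we have $k-b_j=O(s)$ and $\omega_j\to 1$. In particular, $\sigma_j\to j$.
\end{lemma}

\begin{proof}
For $j=1$ we have $k-b_1=s=o(k)$ and $\omega_1=(k+1-\gamma)/(k-s)\to 1$. Assume the claim for $1,\dots,j$. Choose an edge $xx'$ and a vertex $y$ with $\dist(x,y)=j$ and $\dist(x',y)=j+1$. Put
\[Y=\{y'\in N(y):\dist(x,y')=j+1,\ \dist(x',y')\leq j+1\},\qquad W=\sum_{y'\in Y}(\hat y'-\hat y).\]
Then $|Y|=b_j-b_{j+1}$. By \eqref{eq:inner}, $\langle\hat x'-\hat x,W\rangle\geq|Y|\omega_j/2$. The vectors of two distinct edges at $y$ have inner product $1/2$ if their ends are adjacent, and $(1-\omega_1)/2$ otherwise. So the Cauchy--Schwarz inequality gives
\[\tfrac14|Y|^2\omega_j^2\leq\|W\|^2\leq|Y|\big(1+\tfrac{\lambda}{2}\big)+\tfrac12|Y|^2\,|1-\omega_1|.\]
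Hence $|Y|=O(s)$, and $k-b_{j+1}=O(s)$. In particular $b_{j+1}>0$, so $d>j+1$, and $c_{j+1}=o(k)$. Now \eqref{eq:omega} gives $\omega_{j+1}\to 1$.
\end{proof}

Let $n_r$ be the number of vertices $x$ with $\dist(x,gx)=r$. A moved vertex has at most $s$ fixed neighbors, and has none unless $\dist(x,gx)\leq 2$. Thus
\begin{equation}\label{eq:boundary}
|\partial S|\leq s(n_1+n_2).
\end{equation}

\begin{lemma}\label{lem:growth}
Suppose that $m\to\infty$, and fix $r\geq 1$. If no two edges are parallel at distance $r$, then $n_{r+1}+n_{r+2}=\Omega(mn_r)$.
\end{lemma}

\begin{proof}
Let $\dist(x,gx)=r$. At least $2b_r-k=k-O(s)$ neighbors $y$ of $x$ satisfy
\[\dist(y,gx)=\dist(x,gy)=r+1.\]
For such $y$, the number $r'=\dist(y,gy)$ lies in $\{r,r+1,r+2\}$. If $r'=r$, then the edge $xy$ is parallel to its image at distance $r$. So $r'\geq r+1=\dist(x,gy)$. Consequently a given $y$ arises from at most $k-b_{r'}=O(s)$ vertices $x$. Counting the pairs $(x,y)$ proves the lemma.
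\end{proof}

\begin{proposition}\label{prop:c3}
Along a subsequence, $s=O(1)$ and $c_3\geq 2$.
\end{proposition}

\begin{proof}
We first find two edges that are parallel at a bounded distance.

\medskip\noindent\textbf{Case 1.} $\ell$ is even. The points of a shortest cycle of the incidence graph form an isometric $\ell$-cycle in $X$. Its opposite edges, suitably directed, are parallel at distance $\ell/2-1$.

\medskip\noindent\textbf{Case 2.} $\ell=2i+1$ and $s\geq m$. If $P$ is the point-line incidence matrix, then the adjacency matrix of $X$ is $PP^{T}-mI$. There are $nm/(s+1)<n$ lines, so $\theta_d=-m$ and $X$ is geometric.

Take a shortest cycle of the incidence graph, a point $x$ on it and the opposite line $L$. Let $z_1$ be one of the two points of $L$ on the cycle, and let $L'$ be the line opposite to $z_1$. Then $x\in L'$ and
\[\dist(x,L)=\dist(z_1,L')=\dist(x,z_1)=i.\]
By Theorem~\ref{thm:geom}(3), some $z\in L$ has $\dist(x,z)=i+1$. The second point of $L'$ on the cycle is at distance $i-1$ from $L$, so $\dist(z,L')=i$. Each of $z$ and $z_1$ has $\psi_i$ nearest points on $L'$, and $x$ is one of them for $z_1$ but not for $z$. Hence some $x'\in L'$ has $\dist(x',z)=i$ and $\dist(x',z_1)=i+1$. The edges $xx'$ and $z_1z$ are parallel at distance $i$.

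\medskip\noindent\textbf{Case 3.} $s<m$. Then $m>\sqrt k\to\infty$. Suppose that no two edges are parallel at a distance $r\leq 12$. By \eqref{eq:boundary}, $n_r\geq|\partial S|/(2s)$ for some $r\in\{1,2\}$. Six applications of Lemma~\ref{lem:growth} give $|S|=\Omega(m^6|\partial S|/s)$. Hence $|\partial S|/|S|=O(m^{-5})=O(k^{-5/2})$, contrary to Lemma~\ref{lem:girth}.

\medskip
In every case Lemma~\ref{lem:parallel} gives $\gamma=\Omega(s)$. Since $\gamma\leq 6$, we get $s=O(1)$, and so $m\to\infty$. Moreover, $|\partial S|\geq\gamma|S|/2=\Omega(|S|)$, so $n_1+n_2=\Omega(|S|)$ by \eqref{eq:boundary}. By Lemma~\ref{lem:growth}, two edges must be parallel at distance $1$ or $2$. Thus $c_3\geq 2$ by Lemma~\ref{lem:parallel}.
\end{proof}

\subsection{Graphs with $\mu=1$: recognizing the doubled Odd graph}

We continue with the subsequence of Proposition~\ref{prop:c3}. For every fixed $j$ we have $k-b_j=O(1)$ and $\sigma_j\to j$. Call two edges \emph{close} if their vectors differ by $o(1)$. By Lemma~\ref{lem:parallel}, edges that are parallel at a bounded distance are close. We use two observations.
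\begin{enumerate}
\item[(i)] Distinct edges at the same vertex are not close.
\item[(ii)] If $x$ and $y$ are adjacent, then no edge at $x$ is close to an edge at $y$.
\end{enumerate}
The first holds because $\sigma_j\geq 1$ for $j\geq 1$. For the second, suppose that $xx'$ and $yy'$ are close. Then $\sigma(x',y')=1+o(1)$, so $x'$ and $y'$ are adjacent. By \eqref{eq:inner}, $\sigma(x,y')+\sigma(x',y)=4+o(1)$. Both distances are at most $2$, so both equal $2$. Then $xyy'x'$ is a quadrangle, contrary to $\mu=1$.

\begin{lemma}\label{lem:transport}
Eventually $a_1=a_2=a_3=a_4=0$ and $c_3=c_4=2$. If $\dist(x,y)=2$ and $f$ is the common neighbor of $x$ and $y$, then parallelism is a bijection between the edges at $x$ other than $xf$ and the edges at $y$ other than $yf$.
\end{lemma}

\begin{proof}
Let $x,y,f$ be as in the statement, and let $x'$ be one of the $b_2$ neighbors of $x$ at distance $3$ from $y$. Since $c_3\geq 2$, some neighbor $y'\neq f$ of $y$ is at distance $2$ from $x'$. If $\dist(x,y')=3$, then $xx'$ and $yy'$ are parallel. Otherwise $\dist(x,y')=2$. There are $a_2$ such vertices $y'$, and each is at distance $2$ from $a_2$ neighbors of $x$. So all but at most $k-b_2+a_2^2=O(1)$ edges at $x$ are parallel to an edge at $y$. By (i), this correspondence is injective.

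Now take a sequence of boundedly many vertices in which consecutive terms are equal or at distance $2$. All but $O(1)$ edges at its first term are close to an edge at its last term. By (ii), these two terms are not adjacent. If $\lambda>0$, take three points $x,x'',f$ on a line and a neighbor $y$ of $f$ off this line. The sequence $x,y,x''$ gives a contradiction, so $\lambda=0$. If $a_j>0$ for some $j\leq 4$, there is a closed walk of length $2j+1$, and taking every second vertex of it gives a contradiction. Hence $a_1=\dots=a_4=0$.

Since $a_2=0$, the first paragraph applies to every neighbor $x'\neq f$ of $x$, and each of the $c_3-1$ choices of $y'$ gives a parallel edge. By (i), $c_3=2$, and we obtain the stated bijection.

Finally, let $x_0,\dots,x_4$ be a geodesic. If $c_4>c_3$, then some neighbor $z$ of $x_0$ has $\dist(z,x_4)=3$ and $\dist(z,x_3)\neq 2$. As $a_3=0$, we get $\dist(z,x_3)=4$, so $x_0z$ is parallel to $x_3x_4$. But $x_3x_4$ is also parallel to an edge at $x_1$. This contradicts (ii).
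\end{proof}

Characterizations of doubled Odd graphs by their first intersection numbers go back to Koolen~\cite{Koolen}. Here we give a direct argument, modeled on Lemma~\ref{lem:cube}.

\begin{proof}[Proof of Theorem~\ref{thm:mu1}]
Let $\mathcal O$ be the doubled Odd graph of degree $k$, and put $A_0=\{1,\dots,k-1\}$ and $A_1=A_0\cup\{k\}$. Fix an edge $z_0z_1$ of $X$. Denote the vectors of the edges at $z_0$ by $e_k,\dots,e_{2k-1}$, and those of the edges at $z_1$ by $-e_1,\dots,-e_k$, where $e_k=\hat z_1-\hat z_0$. For a vertex $A$ of $\mathcal O$ put
\[v(A)=\hat z_0+\sum_{i\in A}e_i-\sum_{i\in A_0}e_i .\]
The differences $v(A')-v(A)$, for $A'$ adjacent to $A$, are the vectors $e_i$ with $i\notin A$ if $|A|=k-1$, and the vectors $-e_i$ with $i\in A$ if $|A|=k$. Say that a vertex $z$ of $X$ \emph{realizes $A$ with error $\varepsilon$} if $\|\hat z-v(A)\|\leq\varepsilon$ and the vectors of the edges at $z$ can be matched with these $k$ differences, each to within $\varepsilon$. Thus $z_0$ and $z_1$ realize $A_0$ and $A_1$ with error $0$.

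Let $A,A',A''$ be a path in $\mathcal O$. The differences at $A$ and at $A''$, other than the two pointing to $A'$, are the same. By Lemma~\ref{lem:transport}, the corresponding statement holds for a path $z,z',z''$ in $X$, up to the error $\eta=\sqrt{2(1-\omega_2)}=o(1)$. So a realization of $A,A'$ by the ends of an edge $zz'$ extends to $A''$: take the neighbor $z''$ of $z'$ that is matched with $A''$. By induction, every $A$ is realized by a vertex $z_A$ with error $O(\eta)$, where the implied constant depends only on $|A\triangle A_0|$.

Any two of the $e_i$ occur, up to a common sign, among the differences at $A_0$ or at a neighbor of $A_0$. Therefore
\begin{equation}\label{eq:gram}
\langle e_i,e_j\rangle=\tfrac12(1-\omega_1)+O(\eta)=o(1)\qquad(i\neq j).
\end{equation}
For $A,A'$ at bounded distance from $A_0$ we get $\sigma(z_A,z_{A'})=|A\triangle A'|+o(1)$, and hence $\dist(z_A,z_{A'})=|A\triangle A'|$.

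Choose $D\subset A_0$ of size $k-3$ and five distinct elements $p_1,p_2,q_1,q_2,r$ outside $D$. Put
\[Q=\sum_{i,j=1}^2(-1)^{i+j}\hat z_{D\cup\{p_i,q_j\}},\qquad Q'=\sum_{i,j=1}^2(-1)^{i+j}\hat z_{D\cup\{p_i,q_j,r\}},\]
and let $U=u_0-2u_2+u_4$ and $U'=u_1-2u_3+u_5$. Then
\[\|Q\|^2=\|Q'\|^2=\frac{2k}{\gamma}U,\qquad\langle Q,Q'\rangle=\frac{2k}{\gamma}U',\]
so $|U'|\leq U$. With the parameters of Lemma~\ref{lem:transport}, the recurrence \eqref{eq:u} gives
\begin{align*}
\theta_1U&=(k-2)U',\\
\theta_1(u_0-u_2)&=(k-1)(u_1-u_3),\\
\theta_1(u_1-u_3)&=(k-1)(u_0-u_2)-(k-2)U.
\end{align*}
If $U>0$, the first identity gives $\gamma\geq 2$. Since $\max(\lambda,\mu)=1$, Lemma~\ref{lem:support}(1) then gives $\delta\geq 1/2$, a contradiction. So $U=0$. The other two identities now give $\theta_1=k-1$ and $u_0-u_2=u_1-u_3$. Thus $\omega_1=k/(k-1)$ and $\omega_2=1$, that is, $\eta=0$.

Hence every $A$ is realized with error $0$. Since $x\mapsto\hat x$ is injective, $z_A$ is unique, and $A\mapsto z_A$ maps the neighbors of $A$ bijectively onto $N(z_A)$. As $X$ is connected, this map is onto $X$. By \eqref{eq:gram}, $\langle e_i,e_j\rangle=-1/(2k-2)$ for all $i\neq j$. So the only linear relation among $e_1,\dots,e_{2k-1}$, up to a scalar, is $\sum e_i=0$, and $v$ is injective. Therefore $X\cong\mathcal O$, contrary to Lemma~\ref{lem:families}.
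\end{proof}

\subsection{Graphs with large $\mu$}

We now treat the three families in Theorem~\ref{thm:KP}. The diameter $3$ part of the next lemma is the bound of Feit and Wilbrink on the number of fixed points of an automorphism of a symmetric design (see \cite[Chapter 3]{Lander}). We include a short proof.

\begin{lemma}\label{lem:bipartite}
Let $X$ be bipartite. If $d=3$ and $X$ is not a crown graph, or if $d=4$, $k\geq 9$ and $X$ is antipodal, then $\motion(X)\geq n/2$.
\end{lemma}

\begin{proof}
Suppose that $\delta<1/2$ for some $g\neq 1$. Then $g$ preserves both parts. Distinct vertices have distinct neighborhoods, so $g$ moves a vertex in each part. If $x$ is moved, then so is every vertex of $N(x)\triangle N(gx)$. Hence $|S|\geq 4\nu$, where $\nu=k-\mu$.

Let $d=3$. Then $X$ is the incidence graph of a symmetric design on $v=n/2$ points, with $2\leq k\leq v-2$. We have
\[\theta_1=\sqrt\nu,\qquad k^2-\nu=\mu v,\qquad k(v-k)=\nu(v-1).\]
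Passing to the complementary design changes neither $g$ nor $\nu$, so we may assume $k\leq v/2$. Since $4\nu\leq|S|<v$,
\[(v/2-k)^2=v(v/4-\nu)+\nu>\nu .\]
So $k+\sqrt\nu<v/2$. Lemma~\ref{lem:support}(1) now gives $1-\delta\leq\mu/(k-\sqrt\nu)=(k+\sqrt\nu)/v<1/2$, a contradiction.

Let $d=4$, and let $r\geq 2$ be the size of the antipodal classes. The intersection array is $\{k,k-1,k-\mu,1;1,\mu,k-1,k\}$, with $k=r\mu$, $n=2rk$ and $\theta_1=\sqrt k$. If $r=2$, then $|S|\geq 4\nu=n/2$. If $r\geq 3$, then $1-\delta\leq\mu/(k-\sqrt k)\leq 1/2$. Both contradict $\delta<1/2$.
\end{proof}

\begin{lemma}\label{lem:antipodal}
Fix $r\geq 2$. If $X$ is antipodal with classes of size $r$, has diameter $3$ and is not bipartite, then $\motion(X)\geq(1-1/r)n-O(n^{3/4})$.
\end{lemma}

\begin{proof}
The intersection array is $\{k,(r-1)\mu,1;1,\mu,k\}$. So $n=r(k+1)$, $k=1+\lambda+(r-1)\mu$ and $\theta_1+\theta_3=\lambda-\mu$. By Theorem~\ref{thm:godsil}, $\theta_1$ and $\theta_3$ have multiplicity $\Omega(\sqrt k)$. The squares of all eigenvalues sum to $nk$, so $\theta_1$ and $|\theta_3|$ are $O(k^{3/4})$. Hence $\max(\lambda,\mu)=k/r+O(k^{3/4})$ and $\gamma=k-O(k^{3/4})$. Apply Lemma~\ref{lem:support}(1).
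\end{proof}

\begin{remark}\label{rem:taylor}
For $e\geq 3$, the collinearity graph $\Delta$ of the elliptic quadric in $PG(2e-1,2)$ is strongly regular on $2^{2e-1}-2^{e-1}-1$ vertices, and its degree is twice its parameter $\mu$. Hence there is a Taylor graph that is locally $\Delta$ \cite[Section 1.5]{BCN}. It consists of two antipodal vertices and two copies of $\Delta$, so $n=2^{2e}-2^e$. A reflection fixes $2^{2e-2}-1$ points of the quadric. Acting on both copies of $\Delta$, it moves $n/2-2^{e-1}$ vertices of the Taylor graph.
\end{remark}

\subsection{Graphs with large $\lambda$}

\begin{proposition}\label{prop:lambda}
Consider a sequence of distance-regular graphs with $d\geq 3$, $k\to\infty$, $2\leq\mu=o(k)$ and $\lambda=\Omega(k)$, each of motion less than $n/2$. Then $\omega_1\to 1$ along a subsequence.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:geom}(1) and Delsarte's bound, $\theta_d$ is bounded. By Theorem~\ref{thm:geom}(2), we may assume that $X$ is geometric and that $m=-\theta_d\geq 2$ and $d$ are constant. Put $s=k/m$. We may also assume that all $\tau_i$ are constant and that all $u_i$ and $k_i/n$ converge.

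As in \cite{Kivva}, we exploit the multiplicity of $\theta_1$. It tends to infinity by Theorem~\ref{thm:godsil}, so $\sum_ik_iu_i^2/n\to 0$ by Biggs' formula. Let $J\geq 1$ be the least index with $\lim k_J/n>0$. Then $u_J\to 0$ and $c_J=b_{J-1}k_{J-1}/k_J=o(k)$. Let $j$ be the largest index with $\lim u_j>0$. Since $(u_i)$ is decreasing, $j<J$ and $u_{j+1}\to 0$. By \eqref{eq:u},
\[\gamma u_j=b_j(u_j-u_{j+1})-c_j(u_{j-1}-u_j),\]
so $\gamma=b_j+o(k)$. Also $\psi_j\leq c_{j+1}\leq c_J=o(k)$. By Theorem~\ref{thm:geom}(3), $\gamma/s$ tends to the positive integer $m-\tau_j$. If this integer is $1$, then $\psi_1\leq\mu=o(k)$ gives
\[\omega_1=\frac{k+1-\gamma}{(m-1)(s+1-\psi_1)}\to 1,\]
as required. So assume that $\gamma\geq(2-o(1))s$.

A clique not contained in a line meets each line in at most $\psi_1\leq\mu$ points. Such a clique has at most $1+m\mu<s+1$ vertices. So the lines are the only cliques of size $s+1$, and automorphisms permute them.

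Take $g\neq 1$ with $\delta<1/2$. A moved line has at most one fixed point, so the moved lines contain at most $m|S|$ edges of $\partial S$. For a fixed line $L$ put $x_L=|L\cap S|$. A moved point lies on at most one fixed line, so $I=\sum_Lx_L\leq|S|$. There are $nm/(s+1)$ lines in all. By the Cauchy--Schwarz inequality, the number of edges of $\partial S$ on fixed lines is
\[\sum_Lx_L(s+1-x_L)\leq(s+1)\Big(I-\frac{I^2}{nm}\Big)\leq(s+1)|S|\Big(1-\frac\delta m\Big).\]
Lemma~\ref{lem:support}(1) now gives $2(1-\delta)\leq 1-\delta/m+o(1)$. But for $\delta<1/2$ the left-hand side exceeds $1-\delta/m$ by more than $1/(2m)$, a contradiction.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The claim about Taylor graphs is Lemma~\ref{lem:antipodal} with $r=2$. Suppose that there is a sequence of distance-regular graphs with $d\geq 3$, $n\to\infty$ and motion less than $n/2$, none of which is a Johnson, a Hamming or a Taylor graph. By Theorem~\ref{thm:mu1}, we may assume that $\mu\geq 2$. Then $h=1$ in Theorem~\ref{thm:HK}, so $d<k^3/2$ and $k\to\infty$. By Lemma~\ref{lem:support}(1),
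\begin{equation}\label{eq:final}
\gamma<2\max(\lambda,\mu).
\end{equation}
After passing to a subsequence, one of the following cases holds.

\begin{description}
\item[Case A.] $\mu=\Omega(k)$.\\
By Theorem~\ref{thm:KP} and Lemma~\ref{lem:bipartite}, eventually $X$ is antipodal of diameter $3$ and not bipartite. The size $r$ of the antipodal classes is bounded, because $(r-1)\mu\leq k$. Since $X$ is not a Taylor graph, $r\geq 3$. This contradicts Lemma~\ref{lem:antipodal}.

\item[Case B.] $\mu=o(k)$ and $\lambda=o(k)$.\\
By \eqref{eq:final}, $\gamma=o(k)$. Hence $\omega_1=(k+1-\gamma)/(k-\lambda-1)\to 1$.

\item[Case C.] $\mu=o(k)$ and $\lambda=\Omega(k)$.\\
By Proposition~\ref{prop:lambda}, $\omega_1\to 1$ along a subsequence.
\end{description}

In Cases B and C the graphs eventually satisfy the assumptions of Theorem~\ref{thm:gap}. By \eqref{eq:final}, they are Hamming graphs, Johnson graphs, Doob graphs or half cubes. The first two families are excluded by assumption, and the last two by Lemma~\ref{lem:families}.
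\end{proof}

\section{Outlook: Thickness, coherent configurations and small graphs}

\paragraph{Thickness.} The \emph{thickness} of a group is the largest $r$ for which the alternating group of degree $r$ is a quotient of a subgroup. By a theorem of Wielandt, a permutation group of degree $n$ and minimal degree at least $\alpha n$ has thickness $O(\alpha^{-1}\log n)$; see \cite[Section 6]{Kivva}. So Corollary~\ref{cor:babai} improves the bound $O((\log n)^7)$ of \cite{PS} as follows.

\begin{corollary}
If $X$ is a distance-regular graph of diameter at least $3$ on $n$ vertices, other than a Johnson, a Hamming or a crown graph, then $\Aut(X)$ has thickness $O(\log n)$.
\end{corollary}

The half cubes show that the order $\log n$ is attained.

\paragraph{Groups and coherent configurations.} Using the classification of finite simple groups, Liebeck and Saxl \cite{LS} described the primitive groups of minimal degree less than $n/3$, and Guralnick and Magaard \cite{GM} raised the threshold to $n/2$. Theorem~\ref{thm:main} reaches the same threshold for distance-regular graphs, without any transitivity assumption and without the classification. Babai's corresponding conjecture for all primitive coherent configurations was refuted by Eberhard \cite{Eberhard}.

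\paragraph{Open questions.} We have not determined the finitely many exceptions in Theorem~\ref{thm:main}. Does the theorem hold without the assumption $n\geq n_0$? For non-bipartite Taylor graphs, Lemma~\ref{lem:antipodal} and Remark~\ref{rem:taylor} place the correct error term between $n^{1/2}$ and $n^{3/4}$, and it would be interesting to find its order.

\begin{thebibliography}{99}

\bibitem{Babai1} L. Babai, On the automorphism groups of strongly regular graphs I, in: \emph{Proc. 5th Innovations in Theoretical Computer Science}, ACM, 2014, 359--368.

\bibitem{Babai2} L. Babai, On the automorphism groups of strongly regular graphs II, \emph{J. Algebra} 421 (2015), 560--578.

\bibitem{BS} L. Babai, M. Szegedy, Local expansion of symmetrical graphs, \emph{Combin. Probab. Comput.} 1 (1992), 1--11.

\bibitem{BHK} S. Bang, A. Hiraki, J. H. Koolen, Delsarte clique graphs, \emph{European J. Combin.} 28 (2007), 501--516.

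\bibitem{BCN} A. E. Brouwer, A. M. Cohen, A. Neumaier, \emph{Distance-Regular Graphs}, Springer, 1989.

\bibitem{BN} F. C. Bussemaker, A. Neumaier, Exceptional graphs with smallest eigenvalue $-2$ and related problems, \emph{Math. Comp.} 59 (1992), 583--608.

\bibitem{CGSS} P. J. Cameron, J.-M. Goethals, J. J. Seidel, E. E. Shult, Line graphs, root systems, and elliptic geometry, \emph{J. Algebra} 43 (1976), 305--327.

\bibitem{Eberhard} S. Eberhard, Hamming sandwiches, \emph{Combinatorica} 43 (2023).

\bibitem{Godsil} C. D. Godsil, Bounding the diameter of distance-regular graphs, \emph{Combinatorica} 8 (1988), 333--343.

\bibitem{GM} R. Guralnick, K. Magaard, On the minimal degree of a primitive permutation group, \emph{J. Algebra} 207 (1998), 127--145.

\bibitem{HK} A. Hiraki, J. H. Koolen, An improvement of the Ivanov bound, \emph{Ann. Comb.} 2 (1998), 131--135.

\bibitem{KivvaGap} B. Kivva, On the spectral gap and the automorphism group of distance-regular graphs, \emph{J. Combin. Theory Ser. B} 149 (2021); arXiv:1912.10571.

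\bibitem{Kivva} B. Kivva, A characterization of Johnson and Hamming graphs and proof of Babai's conjecture, \emph{J. Combin. Theory Ser. B} 151 (2021); arXiv:1912.11427.

\bibitem{Koolen} J. H. Koolen, On subgraphs in distance-regular graphs, \emph{J. Algebraic Combin.} 1 (1992), 353--362.

\bibitem{KB} J. H. Koolen, S. Bang, On distance-regular graphs with smallest eigenvalue at least $-m$, \emph{J. Combin. Theory Ser. B} 100 (2010), 573--584.

\bibitem{KP} J. H. Koolen, J. Park, A note on distance-regular graphs with a small number of vertices compared to the valency, \emph{European J. Combin.} 34 (2013), 935--940.

\bibitem{Lander} E. S. Lander, \emph{Symmetric Designs: An Algebraic Approach}, Cambridge University Press, 1983.

\bibitem{LS} M. W. Liebeck, J. Saxl, Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces, \emph{Proc. London Math. Soc.} 63 (1991), 266--314.

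\bibitem{LK} C. Lv, J. H. Koolen, On the characterization of geometric distance-regular graphs, arXiv:2601.10330.

\bibitem{PS} L. Pyber, S. V. Skresanov, On the automorphism group of a distance-regular graph, arXiv:2312.00383.

\end{thebibliography}

\end{document}
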